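# A Livšic theorem for partially hyperbolic translations on arithmetic quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that periodic orbits are the only obstructions to the cohomological equation for a class of partially hyperbolic translations on arithmetic quotients of semisimple groups, using a trace identity in quaternion algebras. The same identity gives marked length spectrum rigidity from the closed geodesics of a single quadratic field.

## 1. Introduction

Livšic's theorem [Li] underlies much of the rigidity theory of hyperbolic systems. If $T$ is a transitive Anosov diffeomorphism, it says that a Hölder function whose sum over every periodic orbit vanishes has the form $u\circ T-u$. For partially hyperbolic maps the proof breaks down, since an almost closed orbit can be closed only up to a displacement in the centre direction. Veech [Ve] nevertheless proved the periodic criterion for ergodic automorphisms of tori and sufficiently smooth functions.

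The other standard algebraic examples are translations on quotients $\Gamma\backslash G$ of semisimple groups, such as time-$t$ maps of geodesic flows. Most of these have no periodic points. Katok and Kononenko [KK] introduced different obstructions, attached to closed paths of stable and unstable arcs, and Wilkinson [Wk] showed that these are complete for accessible systems on compact manifolds. This leaves the question of whether periodic orbits suffice for the translations which do have them. As far as we know, the literature contains no positive answer for any such translation.

In this paper we give a positive answer for translations by loxodromic elements of a subgroup $\mathrm{SL}_1(B)$, where $B$ is a quaternion algebra over a number field with at least two infinite places (Theorem 7.2.1). The function need only be bounded and Hölder. The result applies to compact and non-compact quotients of products of copies of $\mathrm{SL}_2(\mathbf R)$ and $\mathrm{SL}_2(\mathbf C)$. It also applies to the translation of $\mathrm{Sp}_{2n}(\mathbf Z)\backslash \mathrm{Sp}_{2n}(\mathbf R)$, for $n\ge3$, by any integral matrix whose characteristic polynomial is irreducible and has no root on the unit circle.

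For cocompact lattices over $\mathbf Q$ or an imaginary quadratic field, we obtain the same conclusion modulo a finite-dimensional space coming from closed one-forms (Theorem 7.3.1). In §8 we deduce that, on a closed arithmetic surface defined over $\mathbf Q$, a negatively curved metric is determined by its lengths on the classes whose hyperbolic length is a rational multiple of that of one given closed geodesic. Known determining sets include sets with small complement [Sa], sets of positive proportion [DM], sets of full growth rate for both metrics [CR], homology classes [GR], subgroups with full limit set [Hao], and specially constructed sparse sets [Ca]. Our set is cut out by a condition on the lengths alone, and these lengths lie in one arithmetic progression.

The periodic orbits we use come from an identity
$$\operatorname{tr}(\gamma_1^n\cdots\gamma_N^n)=\operatorname{tr}(a^{Nn})\qquad(n\in\mathbf Z),$$
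where the $\gamma_j\in \mathrm{SL}_1(B)$ have the same trace as $a$ and no two of them share a fixed point. Its closest antecedents are the families of bounded continued fractions in a fixed quadratic field found by Wilson [Ws], McMullen [Mc] and Mercat [Me]. To treat division algebras we use a different construction, by factorising matrix polynomials. This device is familiar from integrable systems [MV].

We do not settle the question for all translations. In particular, a generic element of $\mathrm{SL}_n(\mathbf Z)$ with $n\ge 3$ lies in no subgroup of the kind we need.

### Outline of the paper

*Construction of the orbits.* In §5 we prove the trace identity and attach to it a closed path with $2N$ stable and unstable sides. In §6 we show that the Katok–Kononenko functional of this path, based at a rational point, is a limit of combinations of sums over periodic orbits. The trace identity is what removes the displacement in the centre direction. Since rational points are dense, the functional then vanishes at every base point. (Density of the commensurator plays a similar role in [Hao].)

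*Solving the equation.* We now control paths of only one shape, so the criteria of [KK, Wk] do not apply. However, the vanishing is a linear relation among translates of eigendistributions of the diagonal torus. Each irreducible representation of $\mathrm{SL}_2$ has at most a two-dimensional space of these, and an explicit calculation in §3 rules out the relation, apart from the exceptions responsible for the one-forms. (For invariant distributions as obstructions, compare [FF, Ra].) It follows in §7 that the function has zero asymptotic variance, and hence is a coboundary by §4.

## 2. General notation

- Let $\mathbf G$ be a connected semisimple group over $\mathbf Q$ which is almost $\mathbf Q$-simple, and suppose that $G=\mathbf G(\mathbf R)^\circ$ has no compact factors. Let $\Gamma\subset G$ be commensurable with $\mathbf G(\mathbf Z)$. We give $X=\Gamma\backslash G$ its invariant probability measure, and write $T_s(\xi)=\xi s$ for $s\in G$.

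- On a connected Lie group, $|g|$ denotes the distance to the identity for a fixed left-invariant Riemannian metric. For $0<\theta\le1$, a function $f$ on $X$ is *$\theta$-Hölder* if $|f(\xi g)-f(\xi)|\ll|g|^\theta$, uniformly for $\xi\in X$ and $|g|\le1$. The *periods* of $f$ for $T_s$ are its sums over the periodic orbits of $T_s$.

- Let $B$ be a quaternion algebra over a number field $F$, split at every real place. We allow $B=M_2(F)$. Put $\mathbf H=\operatorname{Res}_{F/\mathbf Q}\mathrm{SL}_1(B)$ and $H=\mathbf H(\mathbf R)=\prod_{v\mid\infty}H_v$. We fix a non-trivial $\mathbf Q$-homomorphism $\mathbf H\to\mathbf G$. It has finite kernel, and we omit it from the notation.

- Let $a\in\mathbf H(\mathbf Q)$ have reduced trace in $\mathcal O_F$, and no eigenvalue of absolute value $1$ at any infinite place. We call $s\in G$ *admissible* if some positive power of $s$ is conjugate in $G$ to such an element $a$.

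- Let $K=F[a]$, a quadratic étale $F$-algebra, and write $\varepsilon$ for $a$ viewed in $K$. Thus $\bar\varepsilon=\varepsilon^{-1}$. For some $b\in F^\times$ we can identify
$$B=\{m\in M_2(K):J\bar mJ^{-1}=m\},\qquad J=\begin{pmatrix}0&b\\1&0\end{pmatrix},\qquad a=\begin{pmatrix}\varepsilon&0\\0&\varepsilon^{-1}\end{pmatrix}.$$

- For $v\mid\infty$, we identify $H_v$ with $\mathrm{SL}_2(F_v)$ using the homomorphism $K\to F_v$ under which $|\varepsilon|>1$. We write $A=\prod_vA_v$ for the diagonal torus of $H$.

- For $h\in\mathrm{SL}_2$, we put $h^+=h[1:0]$ and $h^-=h[0:1]$ in $\mathbf P^1$.

An element of $\mathbf H(\mathbf Q)$ with integral trace lies in an order of $B$. Hence each of its $\mathbf G(\mathbf Q)$-conjugates has a positive power in $\Gamma$. In particular, admissible translations have periodic points.

## 3. Preliminaries I: Local representation theory

In this section $\mathbf k$ is $\mathbf R$ or $\mathbf C$, with module $|z|_{\mathbf k}=|z|^{[\mathbf k:\mathbf R]}$. We fix a unitary character $\chi$ of the diagonal torus of $\mathrm{SL}_2(\mathbf k)$. An *eigendistribution* of a unitary representation is a distribution vector on which this torus acts by $\chi$.

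### 3.1. Explicit models

By [Kn, Ch. XVI], a non-trivial irreducible unitary representation $\pi$ of $\mathrm{SL}_2(\mathbf k)$ is of one of two kinds.

- **(P)** It is a summand of a unitary principal series, or a complementary series. Its distribution vectors are distributions on $\mathbf k^2\setminus\{0\}$, homogeneous under a quasi-character of modulus $|\cdot|_{\mathbf k}^{-2\sigma}$ with $0<\sigma<1$.
- **(D)** We have $\mathbf k=\mathbf R$, and $\pi$ is a discrete series of weight $l\ge2$. Up to complex conjugation, its distribution vectors are holomorphic functions on the upper half-plane with the action of weight $l$.

**Definition 3.1.1.** We call $\pi$ *exceptional* if $\mathbf k=\mathbf R$ and $\pi$ is a discrete series of weight $2$, or if $\mathbf k=\mathbf C$ and $\pi$ is the principal series of homogeneity $t^{-2}$ (equivalently, $\bar t^{-2}$).

The exceptional representations are those with non-zero relative Lie algebra cohomology in degree one [BW].

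**Lemma 3.1.2.** *Let $\eta$ be an eigendistribution of $\pi$, and let $h\in\mathrm{SL}_2(\mathbf k)$ have $h^\pm\ne\infty$. Write $z$ for the affine coordinate on $\mathbf P^1$.*

*(a) In case (P), $\pi(h)\eta$ is determined by its restriction to the complement of $\{h^+,h^-\}$. There it is a locally constant multiple of $\alpha(z-h^-)\beta(z-h^+)$, where $\alpha,\beta$ are quasi-characters of modulus $|\cdot|_{\mathbf k}^{-\sigma}$ depending only on $\pi$ and $\chi$.*

*(b) In case (D), it is a constant multiple of $(z-h^-)^{-l/2+i\nu}(z-h^+)^{-l/2-i\nu}$, with $\nu\in\mathbf R$ depending only on $\chi$.*

*Proof.* In case (P), $\eta$ is an eigenvector for the identity component of the diagonal torus of $\mathrm{GL}_2(\mathbf k)$. Away from the axes it is therefore a locally constant multiple of $\alpha(z_1)\beta(z_2)$. Since $\chi$ is unitary, $|\alpha|=|\beta|=|\cdot|_{\mathbf k}^{-\sigma}$. A non-zero eigenvector supported on an axis would have homogeneity of modulus $|\cdot|_{\mathbf k}^{-1-r}$ in the transverse variable, for some $r\ge0$. This is impossible as $\sigma<1$.

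In case (D), the eigenvector equation makes $\eta$ a multiple of $z^{-l/2+i\nu}$. In both cases we now apply $h$. ∎

### 3.2. Linear independence of translates

**Proposition 3.2.1.** *Let $N\ge2$, and let $x_j,y_j$, for $j\in\mathbf Z/N$, be $2N$ distinct points of $\mathbf P^1(\mathbf k)$. Let $h_j,h_j'\in \mathrm{SL}_2(\mathbf k)$ satisfy*
$$h_j^+=x_j,\qquad (h'_j)^+=x_{j+1},\qquad h_j^-=(h'_j)^-=y_j.$$
*Let $\pi$ be a separable unitary representation without non-zero invariant vectors, and let $\eta_j,\eta_j'$ be eigendistributions with*
$$\sum_j\big(\pi(h_j)\eta_j+\pi(h_j')\eta_j'\big)=0.$$
*If $\chi\neq1$, then all the $\eta_j,\eta_j'$ vanish. If $\chi=1$, they are distribution vectors of the sum of the exceptional isotypic components of $\pi$.*

*Proof.* Decompose $\pi$ as a direct integral of irreducible representations. Our distributions lie in a Sobolev space of some negative order, which decomposes in the same way, and the hypotheses hold in almost every component. So we may assume that $\pi$ is irreducible and non-trivial. After a translation we may also assume that none of the points is $\infty$.

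Fix $j$, and put $y=y_j$, $x=x_j$ and $x'=x_{j+1}$. All terms of the relation with index other than $j$ are smooth at $y$, and in case (D) they extend holomorphically across $y$. The same is therefore true of the sum of the two terms with index $j$. On each component of a punctured neighbourhood of $y$, that sum is
$$\alpha(z-y)\psi(z),\qquad \psi(z)=c\,\beta(z-x)+c'\beta(z-x'),$$
where in case (D) we read $\alpha,\beta$ as the powers in Lemma 3.1.2(b). If $c=c'=0$ on every component, then $\eta_j=\eta'_j=0$ by that lemma. So suppose $(c,c')\neq(0,0)$.

Let $\mathbf k=\mathbf R$. The functions $\beta(z-x)$ and $\beta(z-x')$ have different logarithmic derivatives at $y$, so $\psi$ vanishes there to order at most one. In case (P), the modulus of the sum is then comparable to $|z-y|^{-\sigma}$ or $|z-y|^{1-\sigma}$, which contradicts smoothness. In case (D), holomorphy forces $-l/2+i\nu=-1$. Thus $\pi$ is exceptional and $\chi=1$.

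Let $\mathbf k=\mathbf C$. Put $w=z-y$ and write $\beta(w)=w^{\beta_1}\bar w^{\beta_2}$, so that $\beta_1-\beta_2\in\mathbf Z$ and $\operatorname{Re}(\beta_1+\beta_2)=-2\sigma$. Since $\alpha$ is unbounded near $0$, we must have $\psi(y)=0$. The leading term of the sum is then a non-zero multiple of
$$\alpha(w)\big(\beta_1\lambda w+\beta_2\bar\lambda\bar w\big),\qquad \lambda=\frac1{y-x}-\frac1{y-x'}\ne0.$$
This is non-zero and positively homogeneous, of a degree with real part $1-2\sigma\in(-1,1)$. It can be the leading term of a smooth function only if it is constant.

The quasi-characters $\alpha(w)w$ and $\alpha(w)\bar w$ are distinct. So, up to complex conjugation, $\alpha(w)=w^{-1}$ and $\beta_2=0$. Then $\sigma=1/2$ and $\beta_1=-1$, so $\beta=\alpha$. Again $\pi$ is exceptional and $\chi=1$. ∎

## 4. Preliminaries II: Hölder vectors and coboundaries

From now on $\pi$ denotes right translation on $\mathcal H=L^2_0(X)$, the space of functions of mean zero. The arguments of this section are standard in kind; compare [Sh].

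### 4.1. Decay of correlations

For $w\in\mathcal H$, put
$$\|w\|_\theta=\|w\|+\sup_{1\ne h\in H}|h|^{-\theta}\|\pi(h)w-w\|.$$
This is finite for bounded $\theta$-Hölder functions. On $H$-smooth vectors it is bounded by a first-order Sobolev norm for $H$.

**Proposition 4.1.1.** *There is $\delta>0$, depending on $\theta$, such that*
$$|\langle\pi(h)w_1,w_2\rangle|\ll e^{-\delta|h|}\|w_1\|_\theta\|w_2\|_\theta\qquad(h\in H).$$

*Proof.* Since $\Gamma$ is irreducible, the restriction of $\mathcal H$ to each simple factor of $G$ has a spectral gap [KM, KS]. Hence some tensor power of $\mathcal H$ is tempered, and it remains tempered on restriction to $H$. By [CHH], we obtain a bound $\ll e^{-\delta_0|h|}S(w_1)S(w_2)$ for $H$-smooth vectors, where $S$ is a Sobolev norm for $H$.

Convolving $w$ with a bump function of radius $r$ on $H$ gives a smooth vector $w^{(r)}$ with
$$\|w-w^{(r)}\|\ll r^\theta\|w\|_\theta,\qquad S(w^{(r)})\ll r^{-M}\|w\|,\qquad \|w^{(r)}\|_\theta\ll\|w\|_\theta, \tag{1}$$
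for a fixed $M$. Now take $r=e^{-\delta_0|h|/(2M+\theta)}$. ∎

In particular $T_a$ is ergodic, and no $H_v$ has a non-zero invariant vector in $\mathcal H$.

### 4.2. A criterion for coboundaries

**Proposition 4.2.1.** *Let $f\in\mathcal H$ be bounded and $\theta$-Hölder. Suppose that*
$$\sum_{k\in\mathbf Z}\langle\pi(a^k)f,w\rangle=0$$
*for every $H$-smooth $w\in\mathcal H$. Then $f=u\circ T_a-u$ for a $(\theta/2)$-Hölder function $u\in\mathcal H$.*

*Proof.* Put $c_k=\langle\pi(a^k)f,f\rangle$. Take $w=f^{(r)}$ and let $r\to0$. By (1), Proposition 4.1.1 and dominated convergence, $\sum_kc_k=0$. Therefore
$$\Big\|\sum_{k=0}^{n-1}\pi(a^k)f\Big\|^2=-\sum_{k\in\mathbf Z}\min(|k|,n)\,c_k$$
is bounded in $n$. If $-u$ is a weak limit point of the Cesàro means of these partial sums, then $f=\pi(a)u-u$.

Let $U^\pm\subset G$ be the horospherical subgroup of elements $g$ with $a^{\mp k}ga^{\pm k}\to1$ as $k\to+\infty$. For $g\in U^+$ we have
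$$\pi(g)u-u=\pi(a^n)\big(\pi(a^{-n}ga^n)u-u\big)-\sum_{k=0}^{n-1}\pi(a^k)\big(\pi(a^{-k}ga^k)f-f\big).$$
The first term tends to zero in $L^2$. So $\|\pi(g)u-u\|_\infty\ll|g|^\theta$ for small $g\in U^+$, and likewise for small $g\in U^-$.

The homomorphism $\mathbf H\to\mathbf G$ is defined over $\mathbf Q$, so it projects non-trivially to every simple factor of $G$. Considering highest weights, we see that $\operatorname{Ad}a$ has an eigenvalue of modulus greater than one on each factor. Hence the ideal $\mathfrak u^++\mathfrak u^-+[\mathfrak u^+,\mathfrak u^-]$ is all of $\mathfrak g$.

By the ball–box theorem [NSW], every small $g\in G$ is a product of boundedly many elements of $U^\pm$ of size $O(|g|^{1/2})$. Thus $\|\pi(g)u-u\|_\infty\ll|g|^{\theta/2}$. The mollifications of $u$ on $G$ then converge uniformly to a Hölder representative, for which the equation holds everywhere. ∎

## 5. A trace identity

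### 5.1. Matrix polynomials

Let $N=4d$ be a power of two, with $d\ge1$. Let $\mathcal Z$ be the set of primitive $N$-th roots of unity, that is, the roots of $Z^{2d}+1$.

For $\kappa=(\kappa_\zeta)\in\mathbf P^1(\mathbf C)^{\mathcal Z}$, consider the following conditions on a matrix $h\in M_2(\mathbf C[Z])$ of degree at most $d$:
$$h(1)=1,\qquad (1,-\kappa_\zeta)\,h(\zeta)=0\quad(\zeta\in\mathcal Z). \tag{2}$$
If $\kappa_\zeta=\infty$, the second condition means that the second row of $h(\zeta)$ vanishes.

For each column, (2) is a system of $2d+2$ linear equations in $2d+2$ unknowns. On the Zariski open set where this system is non-singular, we write $h_\kappa$ for the solution. Its determinant has degree at most $2d$, vanishes on $\mathcal Z$, and is $1$ at $Z=1$. So
$$\det h_\kappa=\tfrac12(Z^{2d}+1).$$
In particular, both $h_\kappa(0)$ and the coefficient $h_\kappa^{\mathrm{top}}$ of $Z^d$ are invertible.

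**Notation 5.1.1.** We put
$$x(\kappa)=h_\kappa(0)^{-1}[1:0],\qquad y(\kappa)=(h_\kappa^{\mathrm{top}})^{-1}[0:1],\qquad \tau\kappa=(\zeta\kappa_\zeta)_\zeta.$$
We call $\kappa$ *generic* if (2) is non-singular at every $\tau^j\kappa$, and the $2N$ points $x(\tau^j\kappa),\,y(\tau^j\kappa)$, for $j\in\mathbf Z/N$, are distinct.

**Lemma 5.1.2.** *The generic $\kappa$ form a dense Zariski open set.*

*Proof.* There are finitely many open conditions on an irreducible variety, so it suffices to satisfy each of them somewhere. Divide $\mathcal Z$ into two sets $\mathcal Z_1,\mathcal Z_2$ of size $d$. Let $P_i$ be the polynomial of degree $d$ vanishing on $\mathcal Z_i$ with $P_i(1)=1$.

Take $\kappa_\zeta=0$ on $\mathcal Z_1$ and $\kappa_\zeta=\infty$ on $\mathcal Z_2$, except that $\kappa_{\zeta_0}=t\in\mathbf C^\times$ for one $\zeta_0\in\mathcal Z_2$. By Lagrange interpolation, one row at a time, (2) has the unique solution
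$$h_\kappa=\begin{pmatrix}P_1&0\\t^{-1}Q&P_2\end{pmatrix}.$$
Here $Q$ is a non-zero polynomial independent of $t$, whose $d$ roots are $1$ and the elements of $\mathcal Z_2\setminus\{\zeta_0\}$. Thus $y(\kappa)=[0:1]$ and $x(\kappa)=[tP_2(0):-Q(0)]$, with $P_2(0)Q(0)\ne0$.

The map $\tau$ multiplies $t$ by $\zeta_0$, which has order $N$. So the points $x(\tau^j\kappa)$ are distinct from each other and from all the $y(\tau^j\kappa)$.

Taking $\zeta_0$ in $\mathcal Z_1$ instead gives an upper triangular solution. Its corner entry is $t$ times a fixed polynomial of degree exactly $d$, so the points $y(\tau^j\kappa)$ are distinct. ∎

**Proposition 5.1.3.** *Let $\kappa\in(\mathbf C^\times)^{\mathcal Z}$ be generic. Then*
$$h_{\tau\kappa}^{-1}\begin{pmatrix}Z&0\\0&1\end{pmatrix}h_\kappa=1+(Z-1)p_\kappa, \tag{3}$$
*where $p_\kappa$ is the idempotent with image $x(\kappa)$ and kernel $y(\kappa)$. If $p_j=p_{\tau^{-j}\kappa}$, then*
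$$\operatorname{tr}\Big(\big(1+(Z-1)p_1\big)\cdots\big(1+(Z-1)p_N\big)\Big)=Z^N+1. \tag{4}$$

*Proof.* Let $L(Z)$ be the left side of (3). At $\zeta\in\mathcal Z$ the determinant of $h_{\tau\kappa}$ has a simple zero, so the image of $h_{\tau\kappa}(\zeta)$ is exactly the line killed by $(1,-\zeta\kappa_\zeta)$. This line is killed by the adjugate of $h_{\tau\kappa}(\zeta)$, and it contains the image of $\operatorname{diag}(\zeta,1)h_\kappa(\zeta)$. Hence $L$ has no pole at $\zeta$, and so is a polynomial.

Since $h_{\tau\kappa}^{\mathrm{top}}$ is invertible, $L$ has degree at most one. Also $L(1)=1$, so $L=1+(Z-1)p_\kappa$ for a constant matrix $p_\kappa$. From $\det L=Z$ we get $\operatorname{tr}p_\kappa=1$ and $\det p_\kappa=0$, so $p_\kappa$ is an idempotent of rank one.

The constant coefficient of (3) shows that $1-p_\kappa$ kills $x(\kappa)$. The leading coefficient shows that $p_\kappa$ kills $y(\kappa)$. Finally, as $\tau^N=1$, the product in (4) telescopes to $h_\kappa^{-1}\operatorname{diag}(Z^N,1)h_\kappa$. ∎

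### 5.2. Descent to the quaternion algebra

Extend the conjugation of $K$ to $K[Z^{\pm1}]$, and to $\Lambda=K[Z]/(Z^{2d}+1)$, by setting $\bar Z=Z^{-1}$. Each homomorphism $\iota:K\to\mathbf C$ sends $\kappa\in\Lambda^\times$ to a point $(\iota\kappa(\zeta))_\zeta$ of $(\mathbf C^\times)^{\mathcal Z}$. Multiplication by $Z$ corresponds to $\tau$.

**Lemma 5.2.1.** *If $N$ is a sufficiently large power of two, there is $\kappa\in\Lambda$ with $\kappa\bar\kappa=b$ which is generic under every $\iota$.*

*Proof.* Let $E$ be the subalgebra of $\Lambda$ fixed by conjugation, so that $\Lambda=K\otimes_FE$. Then $E$ is an algebra over $F\otimes\mathbf Q(\zeta_N)^+$, where $\mathbf Q(\zeta_N)^+$ is the maximal real subfield.

At a fixed finite place of $F$, the local degrees of $F\otimes\mathbf Q(\zeta_N)^+$ are powers of two tending to infinity with $N$. The algebra $B$ ramifies at finitely many places, all of them finite. So $E$ splits $B$ for large $N$, which means that $b=\kappa_0\bar\kappa_0$ for some $\kappa_0\in\Lambda$.

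The $F$-variety defined by $\kappa\bar\kappa=b$ becomes $\mathbf G_m^{\mathcal Z}$ under each $\iota$. Its rational points $\kappa_0z/\bar z$, for $z\in\Lambda^\times$, are Zariski dense. The result follows from Lemma 5.1.2. ∎

**Theorem 5.2.2.** *There exist $N\ge4$ and $\gamma_1,\dots,\gamma_N\in\mathbf H(\mathbf Q)$, each with the same trace as $a$, such that:*

*(a) $\operatorname{tr}(\gamma_1^n\cdots\gamma_N^n)=\operatorname{tr}(a^{Nn})$ for all $n\in\mathbf Z$;*

*(b) at each infinite place $v$, the $2N$ fixed points of the $\gamma_j$ in $\mathbf P^1(F_v)$ are distinct.*

*Proof.* Choose $\kappa$ as in Lemma 5.2.1. The system (2) reads
$$h(1)=1,\qquad (1,-\kappa)h\equiv0\pmod{Z^{2d}+1}.$$
It is defined over $K$ and non-singular, so $h_\kappa\in M_2(K[Z])$. Since $(1,-\kappa)J=-\kappa\,(1,-\bar\kappa)$, the matrix $Z^dJ\bar h_\kappa J^{-1}$ is also a solution. Hence
$$J\bar h_\kappa J^{-1}=Z^{-d}h_\kappa,$$
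and the same holds for every $Z^j\kappa$.

It follows that the left side $L$ of (3) satisfies $J\bar LJ^{-1}=Z^{-1}L$. Comparing coefficients gives $J\bar p_jJ^{-1}=1-p_j$. Therefore
$$\gamma_j=\varepsilon p_j+\varepsilon^{-1}(1-p_j)$$
lies in $B$, and it has norm one and trace $\varepsilon+\varepsilon^{-1}$.

We have $\gamma_j^n=\varepsilon^{-n}(1+(\varepsilon^{2n}-1)p_j)$, so (a) is (4) at $Z=\varepsilon^{2n}$. Part (b) holds because $\kappa$ is generic. ∎

### 5.3. The associated cycles

We fix such elements $\gamma_j$, indexed by $\mathbf Z/N$. At each infinite place, we write $x_j$ and $y_j$ for the attracting and repelling fixed points of $\gamma_j$.

**Definition 5.3.1.** A *cycle* is a family $\mathbf g=(g_j,g_j')_{j\in\mathbf Z/N}$ in $H$ such that
$$\gamma_j=g_jag_j^{-1},\qquad g_j'=g_jn_j^-=g_{j+1}(n_j^+)^{-1},$$
with $n_j^-$ lower unipotent and $n_j^+$ upper unipotent.

If $\mathbf g$ is a cycle, then so is $\mathbf gt=(g_jt,g_j't)$ for every $t\in A$. At each infinite place a cycle satisfies
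$$g_j^+=x_j,\qquad (g_j')^+=x_{j+1},\qquad g_j^-=(g_j')^-=y_j. \tag{5}$$

**Lemma 5.3.2.** *Cycles exist.*

*Proof.* We work at one place. Choose $g_j$ with $\gamma_j=g_jag_j^{-1}$, and let $c_j$ be the upper left entry of $g_j^{-1}g_{j+1}$. Theorem 5.2.2(a) says that
$$\operatorname{tr}\prod_{j=1}^N\big(a^ng_j^{-1}g_{j+1}\big)=\varepsilon^{Nn}+\varepsilon^{-Nn}.$$
Dividing by $\varepsilon^{Nn}$ and letting $n\to\infty$ gives $\prod_jc_j=1$. So we can multiply the $g_j$ on the right by diagonal matrices to make every $c_j$ equal to $1$. Then $g_j^{-1}g_{j+1}=n_j^-n_j^+$. ∎

## 6. Construction of periodic orbits

### 6.1. An exact closing lemma

**Proposition 6.1.1.** *Fix a cycle $\mathbf g$ and $q\in\mathbf G(\mathbf Q)\cap G$. Let $m$ be a sufficiently large integer such that $q\gamma_j^mq^{-1}\in\Gamma$ for all $j$. Then there are $w_{j,k}\in H$ with $|w_{j,k}|\ll e^{-cm}$ such that the points*
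$$\Gamma qg_j'a^kw_{j,k}\qquad(1\le j\le N,\ -m\le k<m),$$
*taken in lexicographic order, traverse a periodic orbit of $T_a$ a whole number of times. Here $c>0$ and the implied constant are independent of $m$.*

*Proof.* Put $\xi_j=\Gamma qg'_ja^{-m}$. The points $\Gamma qg_j$ are fixed by $T_a^m$, so
$$\xi_ja^{2m}=\Gamma qg_{j+1}(a^{-m}n_j^+a^m)^{-1},\qquad \xi_{j+1}=\Gamma qg_{j+1}(a^mn_{j+1}^-a^{-m}).$$
Thus $\xi_{j+1}=\xi_jM_j$, where
$$M_j=a^{2m}e_j,\qquad e_j=(a^{-m}n_j^+a^m)(a^mn_{j+1}^-a^{-m}).$$
The product $M_1\cdots M_N$ is conjugate to $\prod_j(a^{2m}n_j^-n_j^+)$, and hence to $\gamma_1^{2m}\cdots\gamma_N^{2m}$. By Theorem 5.2.2(a), its eigenvalues are exactly $\varepsilon^{\pm2mN}$.

We now work at one place, and put $r=|\varepsilon|^{-2m}$, so that $e_j=1+O(r)$. For a suitable constant $C$ and all large $m$, each $M_j$ maps the closed disc of radius $Cr$ about $[1:0]$ into itself. Each $M_j^{-1}$ does the same about $[0:1]$. Taking fixed points of the product, we obtain lines $\ell_j,\ell_j'$ in these two discs with
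$$\ell_j=M_j\ell_{j+1},\qquad \ell_j'=M_j\ell_{j+1}'\qquad(j\in\mathbf Z/N).$$

Choose $w_j=1+O(r)$ of determinant one, with columns on $\ell_j$ and $\ell_j'$. Then
$$M_jw_{j+1}=w_j\operatorname{diag}(\lambda_j,\lambda_j^{-1}),$$
and the upper left entries give $\lambda_j=\varepsilon^{2m}(1+O(r))$. The product of the $\lambda_j$ is the larger eigenvalue of $M_1\cdots M_N$, namely $\varepsilon^{2mN}$. After multiplying the $w_j$ on the right by diagonal matrices $1+O(r)$, we may therefore assume that $\lambda_j=\varepsilon^{2m}$ for every $j$.

Doing this at every place gives $w_j\in H$ with $\xi_jw_ja^{2m}=\xi_{j+1}w_{j+1}$ for all $j\in\mathbf Z/N$. So $\xi_1w_1$ is periodic.

The matrices $a^{-k}w_ja^k$ are exponentially close to $1$ for $k=0$, and also for $k=2m$, where they equal $e_jw_{j+1}$. Their diagonal entries are constant and their off-diagonal entries have monotone absolute value. So the same estimate holds for $0\le k\le2m$. We take $w_{j,k}=a^{-k-m}w_ja^{k+m}$. ∎

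### 6.2. The functional of a cycle

Let $f$ be bounded and $\theta$-Hölder. For a cycle $\mathbf g$, put
$$R_{\mathbf g,m}f(\xi)=\sum_{j=1}^N\sum_{k=-m}^{m-1}\big(f(\xi g_j'a^k)-f(\xi g_ja^k)\big).$$
For $k<0$, the point $\xi g_j'a^k$ is exponentially close to $\xi g_ja^k$. For $k\ge0$, it is exponentially close to $\xi g_{j+1}a^k$. Regrouping the terms accordingly, we see that $R_{\mathbf g,m}f$ converges uniformly as $m\to\infty$.

The limit $R_{\mathbf g}f$ is continuous and has mean zero. It is the functional of [KK] for the closed path with vertices $\xi g_1,\xi g_1',\xi g_2,\dots$.

**Proposition 6.2.1.** *If $f$ is real, and its periods for $T_a$ lie in a discrete subgroup $\Delta\subset\mathbf R$, then $R_{\mathbf g}f=0$ for every cycle $\mathbf g$.*

*Proof.* Let $\xi=\Gamma q$ with $q\in\mathbf G(\mathbf Q)\cap G$. There are arbitrarily large $m$ as in Proposition 6.1.1. For these, the sum of the terms $f(\xi g_ja^k)$ lies in $\Delta$, since each $\xi g_j$ is fixed by $T_a^m$. By that proposition, the sum of the terms $f(\xi g'_ja^k)$ is within $O(me^{-c\theta m})$ of $\Delta$. Hence $R_{\mathbf g}f(\xi)\in\Delta$.

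By real approximation these points $\xi$ are dense in the connected space $X$. So $R_{\mathbf g}f$ is constant, and it has mean zero. ∎

## 7. The cohomological equation

### 7.1. Passing to eigendistributions

Let $\mathcal N$ be the space of bounded, complex-valued $\theta$-Hölder functions $f$ of mean zero such that $R_{\mathbf g}f=0$ for all cycles $\mathbf g$. For $f\in\mathcal N$ and a unitary character $\chi$ of $A/a^{\mathbf Z}$, put
$$\eta_\chi(f)=\int_A\chi(t)^{-1}\pi(t)f\,dt.$$
By Proposition 4.1.1, this converges weakly to a distribution vector for $H$. The torus $A$ acts on it by $\chi$, and it depends weakly continuously on $\chi$.

**Proposition 7.1.1.** *Let $f\in\mathcal N$.*

*(a) We have $\eta_\chi(f)=0$ for all $\chi\ne1$.*

*(b) If $F$ has at least two infinite places, then $\eta_1(f)=0$. Otherwise $\eta_1(f)$ belongs to the exceptional isotypic components of $\mathcal H$.*

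*(c) If $\eta_1(f)=0$, then $f=u\circ T_a-u$ for a $(\theta/2)$-Hölder function $u\in\mathcal H$.*

*Proof.* Fix a cycle $\mathbf g$. Pair the identity $R_{\mathbf gt}f=0$ with an $H$-smooth vector, multiply by $\chi(t)^{-1}$, and integrate over $A/a^{\mathbf Z}$. All sums and integrals converge absolutely by Proposition 4.1.1, and we obtain
$$\sum_j\big(\pi(g_j')-\pi(g_j)\big)\eta_\chi(f)=0. \tag{6}$$

Suppose $\chi$ is non-trivial on $A_v$. Let $H^v$ be the product of the other factors of $H$, and write $g^v$ for the component of $g$ in $H^v$. For $\phi\in C_c^\infty(H^v)$, the vectors
$$-\pi(\phi)\pi(g_j^v)\eta_\chi(f),\qquad \pi(\phi)\pi\big((g_j')^v\big)\eta_\chi(f)$$
are eigendistributions for $H_v$. By (5), (6) and Theorem 5.2.2(b), Proposition 3.2.1 applies to them, so they vanish. As $\phi$ is arbitrary, this proves (a).

If $F$ has at least two infinite places, then $A/a^{\mathbf Z}$ is non-compact. Its trivial character is then a limit of non-trivial ones, so $\eta_1(f)=0$ by continuity. If there is only one infinite place, we apply Proposition 3.2.1 to (6) with $\chi=1$. This proves (b).

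For (c), let $w$ be $H$-smooth. The function $t\mapsto\sum_k\langle\pi(ta^k)f,w\rangle$ on $A/a^{\mathbf Z}$ is continuous and integrable, and its Fourier transform vanishes. So it vanishes at $t=1$, and Proposition 4.2.1 applies. ∎

### 7.2. The case of at least two infinite places

**Theorem 7.2.1.** *Suppose $F$ has at least two infinite places, and let $s\in G$ be admissible. Let $f:X\to\mathbf R$ be bounded and $\theta$-Hölder, and suppose its periods for $T_s$ lie in a discrete subgroup of $\mathbf R$. Then*
$$f=c+u\circ T_s-u$$
*for a constant $c$ and a $(\theta/2)$-Hölder function $u\in L^2(X)$. In particular, $f$ is a coboundary if and only if all its periods vanish.*

*Proof.* Conjugating by a right translation, we may assume that $s^n=a$. The periods of $f_n=\sum_{k=0}^{n-1}f\circ T_s^k$ for $T_a$ are integer multiples of periods of $f$ for $T_s$. Let $c$ be the mean of $f$. By Proposition 6.2.1 we have $f_n-nc\in\mathcal N$. Proposition 7.1.1 then gives $f_n-nc=u\circ T_a-u$, and we may take $u$ real.

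The function $f'=f-c-u\circ T_s+u$ satisfies $\sum_{k=0}^{n-1}f'\circ T_s^k=0$. It is therefore invariant under $T_a$, hence constant by ergodicity, and hence zero.

If all the periods vanish, summing over one periodic orbit gives $c=0$. The converse is clear. ∎

**Corollary 7.2.2.** *The conclusion of Theorem 7.2.1 holds in each of the following cases.*

*(a) We have $\mathbf G=\mathbf H$, the field $F$ has at least two infinite places, no component of $s$ has an eigenvalue of modulus one, and $T_s$ has a periodic point.*

*(b) We have $\mathbf G=\mathrm{Sp}_{2n}$ with $n\ge3$, and a positive power of $s$ is conjugate to a matrix in $\mathrm{Sp}_{2n}(\mathbf Z)$ whose characteristic polynomial is irreducible over $\mathbf Q$ and has no root of modulus one.*

*Proof.* In (a), a power of $s$ is conjugate into $\Gamma$. A further power is conjugate into the norm one group of an order of $B$, so $s$ is admissible.

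In (b), let $a$ be the given matrix and put $F=\mathbf Q(a+a^{-1})$. This field has degree $n\ge 3$, so it has at least two infinite places. It acts on $\mathbf Q^{2n}\cong F^2$ by self-adjoint operators, so the symplectic form is the trace of an alternating $F$-bilinear form. Thus $a$ lies in $\operatorname{Res}_{F/\mathbf Q}\mathrm{SL}_2\subset\mathrm{Sp}_{2n}$, and $s$ is admissible. ∎

### 7.3. The case of one infinite place

Suppose now that $F$ is $\mathbf Q$ or imaginary quadratic, that $B$ is a division algebra, and that $\mathbf G=\mathbf H$. Then $X$ is compact, and $G$ acts on hyperbolic space of dimension two or three. Let $s\in A$ have upper left entry of modulus greater than one, and let $o$ be a point on its axis. We write $\ell_0$ for translation length.

For a closed $\Gamma$-invariant one-form $\omega=d\Omega$ on hyperbolic space, put
$$f_\omega(\Gamma g)=\Omega(gso)-\Omega(go).$$
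A loxodromic $\gamma\in\Gamma$ determines a compact orbit $X_\gamma=\Gamma gA$, where $g^+$ and $g^-$ are its attracting and repelling fixed points. On $A$, the function $t\mapsto\Omega(gto)$ is a multiple of the signed displacement of $o$ plus a function invariant under $g^{-1}\gamma g$. Hence, for the invariant probability measure on $X_\gamma$,
$$\int_{X_\gamma}f_\omega=\frac{\ell_0(s)}{\ell_0(\gamma)}\int_\gamma\omega. \tag{7}$$

**Theorem 7.3.1.** *Suppose $T_s$ has a periodic point. Let $f:X\to\mathbf R$ be $\theta$-Hölder, with periods in a discrete subgroup of $\mathbf R$. Then*
$$f=c+f_\omega+u\circ T_s-u$$
*for a constant $c$, a $\Gamma$-invariant harmonic one-form $\omega$, and a $(\theta/2)$-Hölder function $u$.*

*Proof.* The element $s$ is admissible, as in Corollary 7.2.2(a). The sum $\sum_{k<n}f_\omega\circ T_s^k$ is the function attached to $\omega$ and $s^n$. So, as in Theorem 7.2.1, we may assume that $s=a$.

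By Matsushima's formula [BW], the exceptional representations have total multiplicity $b_1=\dim H^1(\Gamma,\mathbf C)$ in $\mathcal H$. By Lemma 3.1.2, each has at most a line of $A$-invariant distributions. Proposition 7.1.1 therefore shows that $\eta_1$ has rank at most $b_1$ on $\mathcal N$, and that its kernel consists of coboundaries.

For harmonic $\omega$, the sum defining $R_{\mathbf g,m}f_\omega$ telescopes in $k$. It tends to zero because $\Omega$ is Lipschitz. So $f_\omega$, minus its mean, lies in $\mathcal N$.

If this function is a coboundary, then (7) is independent of $\gamma$. But (7) changes sign when $\gamma$ is inverted, so all periods of $\omega$ vanish, and $\omega=0$. The $b_1$-dimensional space of harmonic forms thus maps injectively, and hence onto, $\mathcal N/\ker\eta_1$. The theorem follows from Proposition 6.2.1 on taking real parts. ∎

**Remark 7.3.2.** We do not decide here whether $f_\omega$ can have all its periods for $T_s$ equal to zero when $\omega\neq0$. Our argument cannot detect this, since every $R_{\mathbf g}$ kills $f_\omega$. If $H^1(\Gamma,\mathbf R)=0$, the conclusion is the same as in Theorem 7.2.1. ⋄

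## 8. Marked length spectra

### 8.1. Assumptions on the manifold

Let $M$ be a closed oriented arithmetic hyperbolic manifold. We assume that $M$ is either a surface with invariant trace field $\mathbf Q$, or a three-manifold with imaginary quadratic invariant trace field. The preimage $\Gamma$ of its fundamental group in $\mathrm{SL}_2(\mathbf R)$ or $\mathrm{SL}_2(\mathbf C)$ is then as in §7.3. It need not be a congruence subgroup.

Fix a closed geodesic $\gamma_0$. Let $\mathcal C$ be the set of closed geodesics having an iterate with the same complex length as some iterate of $\gamma_0$. On a surface, these are the closed geodesics whose length is a rational multiple of $\ell_0(\gamma_0)$.

For a negatively curved Riemannian metric $\mathsf g$ on $M$, we write $\ell_{\mathsf g}(\gamma)$ for the length of the $\mathsf g$-geodesic freely homotopic to $\gamma$.

### 8.2. Rigidity

**Theorem 8.2.1.** *Let $\mathsf g$ and $\mathsf g'$ be negatively curved metrics on $M$.*

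*(a) If $\ell_{\mathsf g}=\ell_{\mathsf g'}$ on $\mathcal C$, then $\mathsf g$ and $\mathsf g'$ have the same marked length spectrum. In particular, they are isometric if $M$ is a surface or if one of them is hyperbolic.*

*(b) If $\ell_{\mathsf g}(\mathcal C)$ lies in a discrete subgroup of $\mathbf R$, then $\mathsf g$ is isometric to a constant multiple of the given arithmetic metric.*

*Proof.* There is a Hölder function $\varphi_{\mathsf g}$ on the hyperbolic unit tangent bundle whose integral over each closed geodesic $\gamma$ is $\ell_{\mathsf g}(\gamma)$ [Le]. In case (a), put $\varphi=\varphi_{\mathsf g}-\varphi_{\mathsf g'}$. In case (b), put $\varphi=\varphi_{\mathsf g}$.

Take $s$ conjugate to an element of $\Gamma$ representing $\gamma_0$. Let $f$ be the pullback to $X$ of the integral of $\varphi$ along the geodesic flow from time $0$ to time $\ell_0(s)$. Every period of $f$ for $T_s$ equals $\int_\gamma\varphi$ for some $\gamma\in\mathcal C$. So Theorem 7.3.1 applies.

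Integrating its conclusion over $X_\gamma$ and using (7), we obtain
$$\int_\gamma\varphi=\frac{c}{\ell_0(s)}\,\ell_0(\gamma)+\int_\gamma\omega$$
for every closed geodesic $\gamma$. Reversing $\gamma$ changes the sign of the last term and leaves the others fixed, so the last term vanishes.

In case (a), taking $\gamma=\gamma_0$ gives $c=0$, so the marked length spectra agree. In case (b), $\ell_{\mathsf g}$ is proportional to $\ell_0$.

Finally, negatively curved metrics with the same marked length spectrum are isometric on a closed surface [Cr, Ot], and in any dimension when one of them is locally symmetric [Ham]. ∎

## References

[BW] A. Borel and N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

[Ca] S. Cantrell, *Sparse spectrally rigid sets for negatively curved manifolds*, arXiv:2310.16545.

[CR] S. Cantrell and E. Reyes, *Marked length spectrum rigidity from rigidity on subsets*, arXiv:2304.13209.

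[CHH] M. Cowling, U. Haagerup and R. Howe, *Almost $L^2$ matrix coefficients*, J. Reine Angew. Math. 387 (1988).

[Cr] C. Croke, *Rigidity for surfaces of non-positive curvature*, Comment. Math. Helv. 65 (1990).

[DM] C. Dilsavor and J. Marshall Reber, *A positive proportion Livshits theorem*, arXiv:2304.01372.

[FF] L. Flaminio and G. Forni, *Invariant distributions and time averages for horocycle flows*, Duke Math. J. 119 (2003).

[GR] A. Gogolev and F. Rodriguez Hertz, *Abelian Livshits theorems and geometric applications*, arXiv preprint, 2020.

[Ham] U. Hamenstädt, *Cocycles, symplectic structures and intersection*, Geom. Funct. Anal. 9 (1999).

[Hao] Y. Hao, *Marked length pattern rigidity for arithmetic manifolds*, arXiv preprint, 2022.

[KK] A. Katok and A. Kononenko, *Cocycles' stability for partially hyperbolic systems*, Math. Res. Lett. 3 (1996).

[KS] D. Kelmer and P. Sarnak, *Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\mathbf R)$*, J. Eur. Math. Soc. 11 (2009).

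[KM] D. Kleinbock and G. Margulis, *Logarithm laws for flows on homogeneous spaces*, Invent. Math. 138 (1999).

[Kn] A. Knapp, *Representation theory of semisimple groups*, Princeton University Press, 1986.

[Le] F. Ledrappier, *Structure au bord des variétés à courbure négative*, Sémin. Théor. Spectr. Géom. 13 (1995).

[Li] A. N. Livšic, *Cohomology of dynamical systems*, Math. USSR-Izv. 6 (1972).

[Mc] C. McMullen, *Uniformly Diophantine numbers in a fixed real quadratic field*, Compos. Math. 145 (2009).

[Me] P. Mercat, *Construction de fractions continues périodiques uniformément bornées*, J. Théor. Nombres Bordeaux 25 (2013).

[MV] J. Moser and A. Veselov, *Discrete versions of some classical integrable systems and factorization of matrix polynomials*, Comm. Math. Phys. 139 (1991).

[NSW] A. Nagel, E. Stein and S. Wainger, *Balls and metrics defined by vector fields I*, Acta Math. 155 (1985).

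[Ot] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).

[Ra] F. Ramírez, *Higher cohomology for Anosov actions on certain homogeneous spaces*, arXiv:1107.4689.

[Sa] N. Sawyer, *Partial marked length spectrum rigidity of negatively curved surfaces*, thesis, Wesleyan University, 2020.

[Sh] R. Shi, *Central limit theorem and cohomological equation on homogeneous spaces*, arXiv:1812.03627.

[Ve] W. Veech, *Periodic points and invariant pseudomeasures for toral endomorphisms*, Ergodic Theory Dynam. Systems 6 (1986).

[Wk] A. Wilkinson, *The cohomological equation for partially hyperbolic diffeomorphisms*, Astérisque 358 (2013).

[Ws] S. M. J. Wilson, *Limit points in the Lagrange spectrum of a quadratic field*, Bull. Soc. Math. France 108 (1980).
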